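\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\vol}{vol}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\A{\mathbf{A}}
\def\PP{\mathbf{P}}
\def\X{\mathcal{X}}
\def\ep{\varepsilon}

\title{How often does a curve have a rational point?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Write down a curve of genus at least $2$ at random, with integer coefficients of size at most $B$. What is the chance that it has a rational point? There are three standard conjectures, one for each of three families.

Stoll \cite[Conjecture 1]{St} conjectured that the average number of rational points on the genus $2$ curves $y^2=F(x)$ is asymptotic to $\gamma/\sqrt B$, where $\gamma=4.7999\ldots$. Poonen and Voloch \cite[Conjecture 2.2(i)]{PV} conjectured that the proportion of hypersurfaces of degree $d>n+1$ in $\PP^n$ with a rational point tends to $0$. Granville \cite{Gr} conjectured that the number of squarefree $t$ with $|t|\le B$ for which a given curve $ty^2=f(x)$ of genus $g\ge2$ has a nontrivial rational point is asymptotic to a constant times $B^{1/(g+1)}$.

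Each prediction comes from counting points of small height, and the difficulty is to show that the large points do not matter. Stoll proved the lower bound in his conjecture. Bhargava \cite{Bh} showed that the density of hyperelliptic curves without rational points tends to $1$ as $g\to\infty$; see also \cite{PS}. Assuming $abc$, Granville obtained the upper bound $B^{1/(g-1)+o(1)}$, and treated split polynomials of large degree. Assuming the weak Lang conjecture, Bresciani \cite{Br} showed that a family of curves of genus at least $2$ over $\PP^1$ with no section has some fiber without rational points.

We will deduce asymptotic formulas for all three families, with power-saving error terms, from Vojta's conjecture (Conjecture~\ref{V} below). Theorem~\ref{T1} gives Stoll's conjecture and its analogue in every genus $g\ge 2$. Theorem~\ref{T2} shows that the proportion of hypersurfaces with a rational point is asymptotic to $c_{n,d}/B$ when $d\ge 2n$. This includes all plane curves of degree at least $4$, but it leaves the range $n+2\le d<2n$ open. Theorem~\ref{T3} gives Granville's conjecture for every $f$. Proofs of Vojta's conjecture have just been announced \cite{Al,OAI}. We have not checked them, or compared their statements with the form we use, so we keep the conjecture as a hypothesis.

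The main step, in Section~\ref{corr}, bounds the number of integer points on a variety by the size of the lattices in its tangent spaces. It rests on the use of high fiber powers and Noetherian induction introduced by Caporaso, Harris and Mazur \cite{CHM}. Vojta's inequality has been applied to tuples of nearby points in \cite{McK} and \cite{Cond}, and Ben-Porath \cite{BP} counts points by slicing and applying uniform Bombieri--Lang. Our covering of residue classes by subvarieties is modeled on \cite{HB}. The argument of Section~\ref{large} is an arithmetic version of the vector field method of Clemens, Ein \cite{Ein} and Voisin \cite{Voi}. The main terms are computed as in \cite{St} and \cite{Gr}.

\section{Families and Lattices}

We write $|\cdot|$ for the sup norm. A point of $\PP^n(\Q)$ is represented by a primitive integer vector $x$, and its height is $|x|$. A sequence of rational points of an irreducible variety is {\bf generic} if each proper closed subset contains only finitely many of its terms. Every sequence has a subsequence that is generic in some geometrically irreducible subvariety.

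\begin{itemize}
\item ({\bf The universal families}) Let $V$ be the space of forms of degree $d$ in $n+1$ variables, and $N=\dim V$. We treat two cases together.

{\it Case I}: $n=1$ and $d=2g+2$ with $g\ge2$. Put
$$\X=\{(F,x,y): y^2=F(x),\ x\ne0,\ y\ne0\},\quad a=N-\tfrac12,\quad e=g-1,\quad r=1.$$
{\it Case II}: $n\ge2$ and $d\ge2n$. Put
$$\X=\{(F,x):F(x)=0,\ x\ne0\},\quad a=N-1,\quad e=d-n-1,\quad r=n-1.$$
In both cases $\X$ is smooth and irreducible, the general fiber of $\X\to V$ has dimension $r+1$, and $1\le r\le e$. In Case II the coordinate $y$ is to be ignored.

\item ({\bf The group}) The group $\Gamma={\rm GL}_{n+1}\times{\bf G}_m$ acts on $\X$ by
$$(A,t)\cdot(F,x,y)=(t^2F\circ A^{-1},Ax,ty).$$
No hyperplane of $V$ is invariant. A geometrically irreducible affine variety of dimension $m$ and degree $\delta$ has $O(B^{m-1+1/\delta+\ep})$ integer points of norm at most $B$ \cite{Pi}. Hence, for every proper closed $\Gamma$-invariant subset $\Sigma\subset V$,
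\begin{equation}\label{inv}
\#\{F\in\Sigma(\Z):|F|\le B\}\ll B^{N-3/2+\ep}.
\end{equation}
This applies in particular to the discriminant locus.

\item ({\bf The constants}) For $x\in\PP^n(\Q)$, let $\rho_x$ be the probability density of $F(x)$ when $F$ is uniformly distributed in $[-1,1]^N$. It is even, nonincreasing on $[0,\infty)$, of size $O(|x|^{-d})$, and supported in an interval of length $O(|x|^d)$. Put
$$w(x)=\int_\R\rho_x(s^2)\,ds\ \ \text{(Case I)},\qquad w(x)=\rho_x(0)\ \ \text{(Case II)}.$$
Then $0<w(x)\ll|x|^{-n-1-e}$, so $\sum_{|x|>H}w(x)\ll 1/H$. We call the full sum $\sum_x w(x)$ $\gamma_g$ in Case I and $c_{n,d}$ in Case II. Stoll's constant is $\gamma_2$.

\item ({\bf Tangent lattices}) A {\bf box} in $\A^M$ is given by real numbers $b_1,\dots,b_M\ge1$. Its norm is $\|v\|=\max|v_j|/b_j$, its points are those with $\|z\|\le1$, and its {\bf size} is $R=\max(2,b_1,\dots,b_M)$. Let $z$ be a smooth integer point of a subvariety $Y\subset\A^M$ of dimension $m$ defined over $\Q$. Let $\lambda_1\le\dots\le\lambda_m$ be the successive minima of the lattice $T_zY\cap\Z^M$ for this norm, and put
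$$\vol_z(Y)=(\lambda_1\cdots\lambda_m)^{-1}.$$
We need two facts from \cite[Chapter VIII]{Cas}. If $T_zY$ is a hyperplane $\sum\ell_jv_j=0$ with $\ell$ a primitive integer vector, Minkowski's second theorem gives
\begin{equation}\label{mink}
\vol_z(Y)\asymp b_1\cdots b_M/\max_j|\ell_j|b_j .
\end{equation}
By {\it transference}, a normed lattice with last minimum $\lambda_m$ has a nonzero integer-valued linear form of dual norm $O_m(1/\lambda_m)$.
\end{itemize}

\section{A Correlation Theorem for Tangent Lattices}\label{corr}

Our hypothesis is \cite[Conjecture 2.3]{Voj}, restricted to rational points.

\begin{conjecture}[Vojta]\label{V}
Let $X$ be a smooth projective variety over a number field $K$, $D$ a simple normal crossings divisor, $A$ an ample divisor, and $\ep>0$. For all $P\in X(K)$ outside a proper closed subset,
$$h_{K_X+D}(P)\le N^{(1)}(D,P)+\ep h_A(P)+O(1).$$
Here heights are relative to $K$, and $N^{(1)}(D,P)$ is the sum of $\log {\rm N}\mathfrak p$ over the primes at which $P$ meets $D$ in a fixed model.
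\end{conjecture}

{\it We assume Conjecture~\ref{V} in everything that follows.} With $D=0$ it gives the weak Lang conjecture: rational points on a variety of general type are not Zariski dense. By \cite[Theorem 1.1]{CHM}, it follows that $\#C(\Q)$ is bounded as $C$ ranges over the curves of a fixed genus $g\ge2$.

\begin{proposition}\label{P1}
Let $W\subset\A^M$ be a geometrically irreducible variety over $\Q$, and $\ep>0$. For every integer point $z$ of $W$ outside a proper closed subset, $T_zW$ is spanned by vectors $v\in\Z^M$ with $|v_j|\le|z|^\ep|z_j|$ for all $j$.
\end{proposition}

{\bf Remarks:}
\begin{enumerate}
\item Vojta's inequality bounds a product of successive minima, whereas the proposition bounds each of them. Its proof is in Appendix 1.
\item The geometric analogue is that a rational curve through a very general point is free. The statement is close in spirit to Peyre's freeness of rational points \cite{Pey} and to Pasten's small arithmetic derivatives \cite{Pas}.
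\end{enumerate}

Applied to a fiber power, Proposition~\ref{P1} shows that many points in one class modulo $q$ force the tangent vectors to be shorter by a factor of $q$.

\begin{proposition}\label{P2}
Given $M$, $\delta$ and $\ep>0$, there is a constant $C$ with the following property. Let $Y\subset\A^M_{\overline\Q}$ be irreducible, of positive dimension and of degree at most $\delta$. Fix a box of size $R$, a positive integer $q\le2R$, and a class in $(\Z/q)^M$. Call an integer point $z$ of $Y$, in this box and this class, {\bf good} if $Y$ is smooth at $z$ and $T_zY$ is spanned by integer vectors of norm at most $CR^\ep/q$, and {\bf bad} otherwise. Then some polynomial of degree at most $C$ vanishes at all bad points but not identically on $Y$.
\end{proposition}

\begin{proof}
Suppose not. For each integer $\nu\ge\delta$ choose a counterexample $Y_\nu,R_\nu,q_\nu$ with $C=\nu$, and let $S_\nu$ be its set of bad points. Thus
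\begin{equation}\label{dense}
\text{a polynomial of degree $\le\nu$ vanishing on $S_\nu$ vanishes on $Y_\nu$.}
\end{equation}
In particular $\#S_\nu>\nu$, so $R_\nu\to\infty$. We may assume that $k=\dim Y_\nu$ is constant. Pick $o_\nu\in S_\nu$.

The polynomials of degree at most $\delta$ vanishing on $Y_\nu$ cut out $Y_\nu$ as a set. By (\ref{dense}) they are exactly those vanishing on $S_\nu$. By Cramer's rule they are therefore spanned by integer polynomials with coefficients at most $R_\nu^{O(1)}$. Let $\tau_\nu$ be the integer vector that lists these coefficients (padded to a fixed length), followed by $q_\nu$ and $o_\nu$. Then $|\tau_\nu|\le R_\nu^\beta$ for some $\beta\ge2$ depending only on $M$ and $\delta$. Substituting $z=o+qu$ in the polynomials, we obtain an algebraic family of closed sets $Y'_\tau\subset\A^M$ with $Y'_{\tau_\nu}=(Y_\nu-o_\nu)/q_\nu$.

Pass to a subsequence for which $\tau_\nu$ is generic in a variety $T$, of dimension $m\ge0$. Choose an integer $s\geq 1$ with
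\begin{equation}\label{s}
s\ep/2>m(\beta+\ep/2).
\end{equation}
Geometric irreducibility and dimension of fibers are constructible conditions. So over a smooth dense open $T^\circ\subset T$ the reduced family is flat, with geometrically integral fibers of dimension $k$. Its $s$-th fiber power is then geometrically integral. Let $W\subset T\times\A^{Ms}$ be the closure of this fiber power.

Apply Proposition~\ref{P1} to $W$ with exponent $\ep/2\beta$. Choose a polynomial $\Phi$, not identically zero on $W$, which vanishes on the exceptional set and on the complement of the locus where $W$ is smooth over $T^\circ$. For large $\nu$ we have $\nu\ge\deg\Phi$, and $\Phi(\tau_\nu,\cdot)$ is not identically zero on $(Y'_{\tau_\nu})^s$. Fix such a $\nu$ and drop it from the notation. Using (\ref{dense}) on one factor at a time, we find $z_i=o+qu_i\in S$ for $1\le i\le s$ such that $\Phi$ is nonzero at $\omega=(\tau,u_1,\dots,u_s)$. The $z_i$ are then smooth points of $Y$, and there is an exact sequence
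\begin{equation}\label{exact}
0\to\bigoplus_{i=1}^sT_{z_i}Y\to T_\omega W\to T_\tau T\to0 .
\end{equation}
We have $|\omega|\le R^\beta$ and $\|u_i\|\le2/q$. So $T_\omega W$ is spanned by integer vectors whose $\tau$-coordinates are at most $R^{\beta+\ep/2}$ and whose $u_i$-components have norm at most $2R^{\ep/2}/q$. Call these vectors {\it small}.

Since $z_i$ is bad, transference gives a nonzero linear form $\ell_i:T_{z_i}Y\cap\Z^M\to\Z$ of dual norm $O(qR^{-\ep})$. Extend it to $\R^M$. Choose $m$ of the coordinates of $\tau$, say $\tau^1,\dots,\tau^m$, whose differentials form a basis of $(T_\tau T)^\vee$. On $T_\omega W\otimes\R$ consider the form
$$\Omega=d\tau^1\wedge\dots\wedge d\tau^m\wedge\ell_1(du_1)\wedge\dots\wedge\ell_s(du_s).$$
By (\ref{exact}), $\Omega$ is nonzero and does not depend on the extensions chosen. Hence it is nonzero on some $m+s$ small vectors.

We evaluate it on them in two ways. The lattice $T_{z_i}Y\cap\Z^M$ is a direct summand of $\Z^M$, so we may use integral extensions; thus the value is a nonzero integer. We may also use extensions of the same dual norm, by Hahn--Banach. This gives
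$$1\ll_s R^{m(\beta+\ep/2)}\,(qR^{-\ep}\cdot R^{\ep/2}/q)^s,$$
which contradicts (\ref{s}) for large $\nu$.
\end{proof}

\begin{proposition}\label{P3}
Let $Z\subset\A^M$ be a geometrically irreducible variety over $\Q$, and $\ep>0$. There is a proper closed subset $Z'\subset Z$ such that, for every box and every $U>0$,
$$\#\{z\in (Z\setminus Z')\cap\Z^M:\ \|z\|\le1,\ \vol_z(Z)\le U\}\ll_{Z,\ep}R^\ep U .$$
\end{proposition}

\begin{proof}
We may take $Z$ closed, of dimension $m\ge1$. Let $Z'$ be the union of the singular locus and the exceptional set of Proposition~\ref{P1}. For the points being counted, the minima $\lambda_j(z)$ of $T_zZ\cap\Z^M$ are then at most $R^\ep$. Choose a prime $p$ with $R^\ep<p\le2R^\ep$. Let $J=O_\ep(1)$ be the least integer with $p^J>2R$, so that an integer point of the box is determined by its class modulo $p^J$.

Fix $0\le i<J$ and a class $o$ modulo $p^i$. Apply Proposition~\ref{P2} to $Z$, then to the components of its intersection with the resulting hypersurface, and so on. By B\'ezout's theorem we obtain $O(1)$ irreducible subvarieties $Y\subset Z$ of degree $O(1)$, such that each of our points in this class is either a good point of some $Y$ or is itself one of the $Y$. Since $T_zY\subset T_zZ$, in both cases
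$$\dim Y\le k_i(z):=\#\{j:\lambda_j(z)\le CR^\ep/p^i\},$$
where $C\ge1$ is the largest of the constants used.

The reduction of $(Y-o)/p^i$ at a place above $p$ has dimension at most $\dim Y$ and degree $O(1)$, so it has $O(p^{\dim Y})$ points over ${\bf F}_p$. Therefore the points with $k_i(z)=k$ in a given class modulo $p^i$ occupy $O(p^k)$ classes modulo $p^{i+1}$. It follows that there are $O(p^{\sum k_i})$ points with a given sequence $(k_0,\dots,k_{J-1})$, and there are $O(1)$ such sequences.

Finally, each index $j$ is counted in $k_i(z)$ for at most $1+\log_p(CR^\ep/\lambda_j(z))$ values of $i$. So for any sequence that occurs,
$$p^{\sum k_i}\le\prod_{j=1}^m\frac{pCR^\ep}{\lambda_j(z)}\ll R^{2m\ep}U.$$
Replace $\ep$ by $\ep/2m$.
\end{proof}

\section{The counting argument, given Proposition~\ref{P3}}

\begin{theorem}\label{T1}
Assume Conjecture~\ref{V}, and let $g\ge2$. Consider the curves $y^2=F(x_0,x_1)$, where $F$ is an integer form of degree $2g+2$ with nonzero discriminant and $|F|\le B$. For some $\delta>0$, their average number of rational points is
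$$\gamma_g\,B^{-1/2}+O(B^{-1/2-\delta}),$$
and the proportion having a rational point is $\frac12\gamma_gB^{-1/2}+O(B^{-1/2-\delta})$.
\end{theorem}

\begin{theorem}\label{T2}
Assume Conjecture~\ref{V}, and let $n\ge2$ and $d\ge2n$. For some $\delta>0$, the proportion of integer forms $F$ of degree $d$ with $|F|\le B$ that have a zero in $\PP^n(\Q)$ is
$$c_{n,d}\,B^{-1}+O(B^{-1-\delta}).$$
\end{theorem}

\subsection{Large points}\label{large}

\begin{lemma}\label{L1}
Let $\ep>0$ and $H_0\ge1$. The number of integer forms $F$ with $|F|\le B$ whose curve or hypersurface has a rational point with $|x|>H_0$ is
$$O\bigl(B^{a+\ep}H_0^{-1/2}+B^{a-1/2+\ep}\bigr).$$
\end{lemma}

\begin{proof}
In Case I, a point with $y=0$ gives a factorization $F=\ell F'$ over $\Z$ with $\ell$ linear and $|\ell||F'|\ll B$. There are $\ll\sum_hh(B/h)^d\ll B^{a-1/2}$ such forms. So in both cases it is enough to consider integer points $z=(F,x,y)$ of $\X$ with $x$ primitive. Group them according to the power of two $H$ with $H/2<|x|\le H$. For each $H$ use the box with sides $B$ for $F$, $H$ for $x$, and $(NBH^d)^{1/2}$ for $y$.

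The space $T_z\X$ consists of the $(G,\xi,\eta)$ with
$$G(x)+\nabla F(x)\cdot\xi-2y\eta=0 .$$
The coefficients of $G$ in this equation are the monomials of degree $d$ in $x$. They are coprime and the largest is $\gg H^d$. So (\ref{mink}) gives
\begin{equation}\label{amb}
\vol_z(\X)\ll B^aH^{-e}.
\end{equation}

We have two kinds of integer tangent vectors at our disposal; here $X_0,\dots,X_n$ are the variables of $F$, and $\mathbf e_i$ are the standard basis vectors.
\begin{enumerate}
\item The vectors $(2F,0,y)$ and $(-X_j\partial_iF,\,x_j\mathbf e_i,\,0)$ span the tangent space to the $\Gamma$-orbit of $z$. They have norm $O(1)$.
\item The vectors $(G,0,0)$, where $G$ is $x_iX_j-x_jX_i$ times a monomial, have norm $O(H/B)$.
\end{enumerate}
The first kind project onto the whole $(\xi,\eta)$-space, and the second kind span the kernel of this projection. Together they span $T_z\X$.

We now prove the bound for the points lying on a closed subset $Z\subset\X$, by Noetherian induction. We may assume that $Z$ is geometrically irreducible, and we may discard any proper closed subset of it. Let $Z^+$ be the closure of $\Gamma Z$, and $c$ its codimension in $\X$. If $Z^+$ does not dominate $V$, we are done by (\ref{inv}). Suppose that it does. Its fibers over $V$ are stable under the scaling of $x$ and $y$, so they have dimension at least $1$. Therefore
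$$c\le r\le e .$$

Apply generic smoothness to the equivariant map $\Gamma\times Z\to Z^+$. It shows that for $z$ in a dense open subset of $Z$, the space $T_zZ$ and the vectors of the first kind span a subspace of codimension $c$ in $T_z\X$. Take independent vectors realizing the minima of $T_zZ\cap\Z^M$. Complete them to a basis of $T_z\X$, using vectors of the first kind and then exactly $c$ vectors of the second kind. The product of the norms of this basis is at least $1/\vol_z(\X)$. By (\ref{amb}),
$$\vol_z(Z)\ll(H/B)^c\vol_z(\X)\ll B^{a-c}H^{c-e}.$$
Fix $\ep'>0$. By Proposition~\ref{P3}, outside a proper closed subset of $Z$ the number of points with a given $H$ is
\begin{equation}\label{dyad}
O\bigl((BH)^{\ep'}B^{a-c}H^{c-e}\bigr).
\end{equation}

It remains to sum over $H>H_0$, with $\ep'$ small. If $c=0$ the sum is $O(B^{a+\ep}H_0^{-1/2})$. If $1\le c<e$ it is $O(B^{a-1+\ep})$.

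If $c=e$, then $c=r$. So for $F$ in a dense $\Gamma$-invariant open subset of $V$, the fiber of $Z^+$ over $F$ has finite image in $\PP^n$. The general point of $Z$ lies over this open subset, since otherwise $Z^+$ would not dominate $V$. Thus, as functions on $Z$, the ratios of the coordinates of $x$ are algebraic over the field generated by the coefficients of $F$. Outside a proper closed subset of $Z$ this gives $H\ll B^{\kappa}$, with $\kappa$ depending only on $Z$. Taking $\ep'$ small in terms of $\kappa$, the sum of (\ref{dyad}) is again $O(B^{a-1+\ep})$.
\end{proof}

\subsection{Small points}

Fix $x$ with $|x|=H\le B$. The integer forms vanishing at $x$ make up a lattice of rank $N-1$. Its covolume is the Euclidean length of the vector of monomials in $x$, which is $\asymp H^d$. Its covering radius is $O(H)$, by the vectors of the second kind. So for each integer $m$,
$$\#\{F:|F|\le B,\ F(x)=m\}=2^NB^{N-1}\rho_x(m/B)+O(B^{N-2}H^{1-d}).$$
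In Case II take $m=0$. In Case I sum over $m=y^2$ for the $O(B^{1/2}H^{d/2})$ possible integers $y$, and use the monotonicity of $\rho_x$ to replace the sum by an integral. In both cases, the number of pairs consisting of a form and a rational point over $x$ is
\begin{equation}\label{fixed}
2^Nw(x)B^a+O(B^{a-1/2}).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{T1} and \ref{T2}]
Put $H_0=B^\theta$ with $\theta>0$ small, and call a point {\it low} if $|x|\le H_0$. Summing (\ref{fixed}), the number of pairs consisting of a form and a low point is
\begin{equation}\label{total}
2^NB^a\sum_{x\in\PP^n(\Q)}w(x)+O\bigl(B^a/H_0+B^{a-1/2}H_0^{n+1}\bigr).
\end{equation}
Three types of pairs contribute only $O(B^{a-1/2+\ep}H_0^{O(1)})$ to this count.
\begin{enumerate}
\item Pairs in which $F$ has discriminant zero. This follows from (\ref{inv}).
\item In Case I, pairs with $y=0$. There are $O(B^{N-1})$ of these for each $x$.
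\item Pairs in which $F$ has low points over two distinct $x,x'$. Prescribing $F(x)$ and $F(x')$ leaves $O(B^{N-2})$ forms. There is one possibility for these two values in Case II, and there are $O(BH_0^d)$ in Case I.
\end{enumerate}
Each remaining form with a low point is counted exactly twice in (\ref{total}) in Case I, and exactly once in Case II.

By Lemma~\ref{L1}, only $O(B^{a-\theta/2+\ep})$ forms have a point that is not low. In Case I those with nonzero discriminant carry $O(1)$ rational points each, by \cite{CHM}. Choose $\theta$ and then $\ep$ small, and divide by the total number of forms, which is $(2B)^N(1+O(1/B))$.
\end{proof}

\section{Twists of a fixed curve}\label{twists}

\begin{theorem}\label{T3}
Assume Conjecture~\ref{V}. Let $f\in\Z[x]$ be separable of degree $2g+1$ or $2g+2$, with $g\ge2$. There are $\kappa_f>0$ and $\delta>0$ such that the number of squarefree $t$ with $|t|\le B$ for which $ty^2=f(x)$ has a rational solution with $y\ne0$ is
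$$\kappa_fB^{1/(g+1)}+O(B^{1/(g+1)-\delta}).$$
\end{theorem}

Let $F$ be the homogenization of $f$ of degree $d=2g+2$. For $x\in\PP^1(\Q)$ with $F(x)\ne0$, write $F(x)=t(x)y(x)^2$ with $t(x)$ squarefree and $y(x)\geq 1$ an integer. Let $S$ be the set of such $x$ with $|t(x)|\le B$. Up to an error of $1$, the number we want is $\#t(S)$. Put
$$H_*=B^{1/d},\qquad\theta=1/20,\qquad H_1=H_*^{1+\theta},\qquad Y_1=H_*^{3\theta}.$$

\begin{lemma}\label{L2}
The number of $x\in S$ with $|x|>H_1$ is $O(H_*^{2-\theta+\ep})$. So is the number of $x\in\PP^1(\Q)$ with $|x|\le H_1$ and $y(x)>Y_1$.
\end{lemma}

\begin{proof}
Let $\mathcal T=\{(t,y,x):ty^2=F(x)\ne0\}$. Consider its integer points with $x$ primitive and with $|t|,|y|,|x|$ in dyadic ranges ending at $T,Y,H$. Use the box with these sides.

The equation of the tangent space has $\nabla F(x)$ among its coefficients. Since $F$ is separable, $|\nabla F(x)|\gg H^{d-1}$, and the two entries of $\nabla F(x)$ have bounded greatest common divisor. So (\ref{mink}) gives $\vol_z(\mathcal T)\ll TYH^{2-d}$.

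The fibers of $\mathcal T\to\PP^1$ have tangent vectors $(dt,0,x)$ and $(-2t,y,0)$ at $z$, of norm $O(1)$, and these span. If an irreducible $Z\subset\mathcal T$ dominates $\PP^1$, then at a general point these vectors and $T_zZ$ span $T_z\mathcal T$. As in Lemma~\ref{L1}, it follows that $\vol_z(Z)\ll\vol_z(\mathcal T)$. Apply Proposition~\ref{P3} and Noetherian induction. Apart from those lying over a fixed finite subset of $\PP^1(\Q)$, the number of our points is
$$\ll H^\ep\,TYH^{2-d}\ll H^\ep\min\bigl(T^{1/2}H^{2-d/2},\ H^2/Y\bigr),$$
because $TY^2\ll H^d$. Now sum over dyadic ranges. The first term of the minimum gives the first assertion, since $d/2-2\ge1$. The second term gives the second.
\end{proof}

With these two estimates, a routine sieve (Appendix 2) yields the following.

\begin{lemma}\label{L3}
There is a constant $\kappa_0>0$ with $\#S=\kappa_0H_*^2+O(H_*^{2-\theta+\ep})$.
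\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $G$ be the group of $\sigma\in{\rm PGL}_2(\Q)$ for which $F\circ\sigma$ is $F$ times the square of a rational number. This is well defined since $d$ is even, and it is finite. We have $t(\sigma x)=t(x)$ for $\sigma\in G$, so $G$ acts on $S$, freely outside a finite set. Since $H_*^2=B^{1/(g+1)}$, the theorem will follow with $\kappa_f=\kappa_0/\#G$ once we prove this claim: {\it there are $O(H_*^{2-\theta+\ep})$ pairs $x,x'\in S$ with $t(x)=t(x')$ and $x'\notin Gx$.}

Such a pair lifts to a rational point of the surface $u^2=F(x)F(x')$. This surface is the quotient of the square of the curve $y^2=F(x)$ by the diagonal hyperelliptic involution. The involution has isolated fixed points, so the quotient has only nodes and has ample canonical class. It is therefore of general type. By the weak Lang conjecture, our pairs lie in a finite set together with finitely many geometrically irreducible curves $E\subset\PP^1\times\PP^1$ over $\Q$.

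If $E$ is a fiber of either projection, it contains $O(1)$ of our pairs, by Faltings' theorem. Otherwise each of $x,x'$ determines the other up to $O(1)$ choices, and it is enough to show that one of them lies in a fixed thin subset of $\PP^1(\Q)$. Indeed, a thin set has $O(H_1)$ points of height at most $H_1$ \cite[\S9.7]{Se}, and Lemma~\ref{L2} accounts for the larger ones.

If $E$ has degree at least $2$ over one of the factors, the corresponding coordinate lies in a thin set. If not, $E$ is the graph of some $\sigma\in{\rm PGL}_2(\Q)$, and we may assume $\sigma\notin G$. Then the rational function $(F\circ\sigma)/F$ is not a square over $\Q$, because $F$ is separable. The points at which it takes a square value form a thin set. This proves the claim.
\end{proof}

\section{Behavior in the range $n+2\le d<2n$}

The constant $c_{n,d}$ makes sense as soon as $d\ge n+2$, and the count of low points is unchanged. What fails is the inequality $c\le e$ in the proof of Lemma~\ref{L1}. For example, when $d\le 2n-3$ the lines on a general hypersurface sweep out a locus with $c=e+2$. A single rational line carries infinitely many rational points, so on such a locus one should count the lines instead. We do not know how to treat all the loci that can occur. This suggests the first of two questions.

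\begin{enumerate}
\item Does Theorem~\ref{T2} hold for all $d\ge n+2$?
\item Stoll \cite{St} also predicts that, for $m\le7$, the proportion of genus $2$ curves with at least $m$ pairs of rational points is asymptotic to a constant times $B^{-m/2}$. Theorem~\ref{T1} is the case $m=1$. Does Proposition~\ref{P3}, applied to the $m$-th fiber power of $\X$ over $V$, give the others?
\end{enumerate}

\section{Appendix 1: Proof of Proposition~\ref{P1}}

We first extend Vojta's inequality from the canonical bundle to line bundles of $1$-forms. Then we produce such a line bundle from a sequence of counterexamples.

\subsection{How large can a line bundle of $1$-forms be?}

\begin{lemma}\label{L4}
Let $X$ be a smooth projective variety over $\Q$, $A$ an ample divisor, and $D$ a simple normal crossings divisor. Let $L\to\Omega^1_X(\log D)$ be a nonzero map from a line bundle. If $P_\nu\in X(\Q)$ is a generic sequence with $N^{(1)}(D,P_\nu)=O(1)$, then $\limsup h_L(P_\nu)/h_A(P_\nu)\le0$.
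\end{lemma}

We use three results. In the first two, $\alpha$ is a {\it movable class} on a complex projective manifold, that is, a real linear form on the N\'eron--Severi group that is nonnegative on effective divisors. Slopes are taken with respect to $\alpha$.
\begin{itemize}
\item Torsion-free sheaves have unique Harder--Narasimhan filtrations, and minimal and maximal slopes are additive in tensor products modulo torsion \cite{GKP}.
\item A foliation whose minimal slope is positive has algebraic leaves \cite[Theorem 1.1]{CP}.
\item In characteristic $0$, a dominant morphism of projective varieties becomes a toroidal morphism of smooth varieties with simple normal crossings boundaries after birational modification of source and target over the ground field. The boundary of the source may be taken to contain the preimage of any given proper closed subset \cite[Theorem 1.1]{ADK}.
\end{itemize}

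\begin{proof}[Proof of Lemma~\ref{L4}]
Suppose the limit superior is positive. By Northcott's theorem $h_A(P_\nu)\to\infty$. If $\mathcal M$ is numerically trivial then $A+k\mathcal M$ is ample for all $k\in\Z$, so $h_{\mathcal M}(P_\nu)=o(h_A(P_\nu))$. Passing to a subsequence, we may therefore assume that
$$\alpha(\mathcal M)=\lim h_{\mathcal M}(P_\nu)/h_A(P_\nu)$$
exists for every line bundle $\mathcal M$ on $X_{\overline\Q}$, and that $\alpha(L)>0$. The class $\alpha$ is movable because the sequence is generic. It is Galois invariant because the points are rational.

Let $\mathcal E=T_X(-\log D)$. Let $\mathcal F\subset\mathcal E$ be the step of the Harder--Narasimhan filtration that collects the positive slopes; it may be zero. By uniqueness it is defined over $\Q$. Put $\mathcal K=(\mathcal E/\mathcal F)^\vee\subset\Omega^1_X(\log D)$. The slopes of $\mathcal F^\vee$ are negative, so $L\to\mathcal F^\vee$ vanishes and $L\subset\mathcal K$. The slopes of $\mathcal K$ are nonnegative, so the line bundle $L'=\det\mathcal K$ satisfies
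\begin{equation}\label{pos}
\alpha(L')\ge\alpha(L)>0 .
\end{equation}

The map $\wedge^2\mathcal F\to\mathcal E/\mathcal F$ induced by the Lie bracket vanishes, by comparison of slopes. So if $\mathcal F\ne0$, its saturation in $T_X$ is a foliation. This foliation has positive minimal slope, since it contains $\mathcal F$ with the same rank, and hence it has algebraic leaves. Thus there is a dominant rational map $\varphi:X\dashrightarrow Q$ over $\Q$, with $\dim Q=k={\rm rank}\,\mathcal K\ge1$, such that $\mathcal K$ is generically $\varphi^*\Omega^1_Q$. (If $\mathcal F=0$, take the identity.)

Choose a birational morphism $\sigma:X'\to X$ and a model of $Q$ such that $\varphi:(X',D')\to(Q,\Delta)$ is toroidal, with $D'\supset\sigma^{-1}(D)$. Then $\varphi^*\Omega^1_Q(\log\Delta)$ is a subbundle of $\Omega^1_{X'}(\log D')$. The map $\sigma^*L'\to\Omega^k_{X'}(\log D')$ therefore factors through the line subbundle $\varphi^*(K_Q+\Delta)$, and
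$$\varphi^*(K_Q+\Delta)\sim\sigma^*L'+\Theta,$$
where $\Theta\ge0$ is the divisor of zeros of this factorization.

We claim that {\it every component $E$ of $\varphi^{-1}(\Delta)$ not contained in $\sigma^{-1}(D)$ is contained in $\Theta$.} Work at a general point of $E$, with a local equation $u$ for $E$. A generator of $\sigma^*L'$ gives a $k$-form without poles, so its contraction with $u\,\partial/\partial u$ vanishes along $E$. On the other hand, if $v$ is a local equation for $\Delta$, then $u\,\partial/\partial u$ pairs with $dv/v$ to give ${\rm ord}_E(\varphi^*v)>0$ along $E$. So this vector field has nonzero image in $\varphi^*T_Q(-\log\Delta)|_E$. Its contraction with a generator of $\varphi^*(K_Q+\Delta)$ is then nonzero along $E$. The ratio of the two generators must vanish on $E$, as claimed.

Lift the $P_\nu$ to $X'$. The claim gives
$$N^{(1)}(\Delta,\varphi P_\nu)\le N^{(1)}(D,P_\nu)+N^{(1)}(\Theta,P_\nu)+O(1)\le h_\Theta(P_\nu)+O(1).$$
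The sequence $\varphi P_\nu$ is generic in $Q$, and its height is $O(h_A(P_\nu))$. By Conjecture~\ref{V} on $Q$, for every $\ep>0$,
$$h_{L'}(P_\nu)+h_\Theta(P_\nu)\le h_\Theta(P_\nu)+\ep h_A(P_\nu)+O(1).$$
So $\alpha(L')\le0$, contradicting (\ref{pos}).
\end{proof}

\subsection{Where does the line bundle come from?}

Suppose Proposition~\ref{P1} fails. Then $\dim W\ge1$, and there is a generic sequence $z_\nu$ of counterexamples. Let $X$ be a smooth projective model of $W$ on which each coordinate $z_j$ is a morphism to $\PP^1$, and such that the reduced union $D$ of their polar divisors has simple normal crossings. Discard finitely many terms. Then $z_\nu$ lifts to a point $P_\nu$ near which $X$ and $W$ are isomorphic, and a coordinate vanishes at $z_\nu$ only if it vanishes on $W$. We have $h_A(P_\nu)\asymp\log|z_\nu|$. Since $z_\nu$ is integral, $N^{(1)}(D,P_\nu)=O(1)$.

Fix a projective model of $X$ over $\Z$ to which $\mathcal E=T_X(-\log D)$ extends as a vector bundle, and a continuous norm on $\mathcal E$ over $X(\R)$. The fiber $\mathcal E_P$ at a rational point is then a normed lattice. Near each point of $X$, either $dz_j$ or $dz_j/z_j$ is a regular section of $\mathcal E^\vee$, according as $z_j$ is finite or infinite there. So at each place of $\Q$,
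$$|dz_j(\xi)|\ll\max(1,|z_j(P)|)\,\|\xi\|\qquad(\xi\in\mathcal E_P),$$
with constant $1$ at almost all primes. Hence a fixed integer multiple of $(dz_1,\dots,dz_M)$ maps $\mathcal E_{P_\nu}$ onto a sublattice of full rank in $T_{z_\nu}W\cap\Z^M$. It sends $\xi$ to a vector $v$ with $|v_j|\ll|z_j(P_\nu)|\,\|\xi\|$.

Since $z_\nu$ is a counterexample, the last minimum of $\mathcal E_{P_\nu}$ must be $\gg|z_\nu|^\ep$. By transference there is a primitive $\ell_\nu\in\mathcal E_{P_\nu}^\vee$ with $\|\ell_\nu\|\ll|z_\nu|^{-\ep}$. It defines a rational point $P'_\nu$ on the bundle $\pi:\PP\to X$ of lines in $\mathcal E^\vee$. For the tautological subbundle $L\subset\pi^*\mathcal E^\vee$ we have
$$h_L(P'_\nu)=-\log\|\ell_\nu\|+O(1)\ge\ep\log|z_\nu|-O(1).$$
As $k\pi^*A-L$ is ample for large $k$, the height of $P'_\nu$ is $O(\log|z_\nu|)$.

Pass to a subsequence that is generic in a subvariety of $\PP$; this subvariety dominates $X$. Take a resolution $X_1$ of it on which the reduced preimage $D_1$ of $D$ has simple normal crossings. Because $X_1\to X$ is dominant, the composite
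$$L\to\pi^*\Omega^1_X(\log D)\to\Omega^1_{X_1}(\log D_1)$$
is nonzero. The lifts of the $P'_\nu$ to $X_1$ now contradict Lemma~\ref{L4}. \qed

\section{Appendix 2: Proof of Lemma~\ref{L3}}

We keep the notation of Section~\ref{twists}. Let $\sigma_p(j)$ be the measure of the set of primitive $x\in\Z_p^2$ with $p^{2j}\mid F(x)$, and put $\sigma(m)=\prod_p\sigma_p(v_p(m))$. Since $F$ is separable, Hensel's lemma gives $\sigma_p(j)\ll p^{-2j}$, and so $\sigma(m)\ll m^{-2+\ep}$.

The plane region $|F|\le u$ has area $A_Fu^{2/d}$ with $0<A_F<\infty$. Again by separability, the part of it with $|x|>H_1$ has area $O(uH_1^{2-d})$. Let $n(u,m)$ be the number of $x\in\PP^1(\Q)$ with $|x|\le H_1$, $0<|F(x)|\le u$ and $m^2\mid F(x)$. Count lattice points in each of at most $m^4$ classes modulo $m^2$ by Lipschitz's principle \cite{Dav}, and impose primitivity by M\"obius inversion. This gives
\begin{equation}\label{num}
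n(u,m)=\tfrac12\sigma(m)\bigl(A_Fu^{2/d}+O(uH_1^{2-d})\bigr)+O(m^4H_1\log 2H_1).
\end{equation}

The indicator function of $S$ is $\sum\mu(m)$, summed over the pairs $(y,m)$ with $ym\mid y(x)$ and $|F(x)|\le By^2$. For $|x|\le H_1$, restricting to $ym\le Y_1$ changes this sum only when $y(x)>Y_1$, and then by $O(H_1^\ep)$. So Lemma~\ref{L2} gives
$$\#S=\sum_{ym\le Y_1}\mu(m)\,n(By^2,ym)+O(H_*^{2-\theta+\ep}).$$
Insert (\ref{num}). Its two error terms contribute
$$\ll BH_1^{2-d}Y_1^{1+\ep}+H_1^{1+\ep}Y_1^{5}\ll H_*^{2-\theta+O(\ep)},$$
since $d\ge6$ and $\theta=1/20$. As $4/d\le2/3$, the series
$$\kappa_0=\frac{A_F}2\sum_{y\ge1}y^{4/d}\sum_{m\ge1}\mu(m)\sigma(ym)$$
converges absolutely, and the terms with $ym>Y_1$ contribute $O(Y_1^{-1/3+\ep})$. This proves the asymptotic formula.

It remains to see that $\kappa_0>0$. The inner sum equals
$$\prod_p\bigl(\sigma_p(v_p(y))-\sigma_p(v_p(y)+1)\bigr).$$
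Every factor is nonnegative, and the factors with $p\nmid y$ are $1-O(p^{-2})$. Take $y=y(x)$ for any $x$ with $F(x)\ne0$. Then every factor is the measure of a nonempty open set, and the product is positive. \qed

\begin{thebibliography}{99}
\bibitem{ADK} D. Abramovich, J. Denef and K. Karu, Weak toroidalization over non-closed fields, {\it Manuscripta Math.} 142 (2013).
\bibitem{Al} L. Alp\"oge, announcement of 7 December 2026, as reported in G. C. Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015, \S1.4.
\bibitem{BP} O. Ben-Porath, Enumerative Galois theory via uniform Bombieri--Lang, arXiv:2612.46628.
\bibitem{Bh} M. Bhargava, Most hyperelliptic curves over $\Q$ have no rational points, arXiv:1308.0395.
\bibitem{Br} G. Bresciani, A higher dimensional Hilbert irreducibility theorem, arXiv:2101.01090.
\bibitem{CP} F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, {\it Publ. Math. IH\'ES} 129 (2019).
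\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, Uniformity of rational points, {\it J. Amer. Math. Soc.} 10 (1997).
\bibitem{Cas} J. W. S. Cassels, {\it An Introduction to the Geometry of Numbers}, Springer, 1959.
\bibitem{Cond} Counting elliptic curves over $\Q$ by conductor, preprint, arXiv:2612.24983.
\bibitem{Dav} H. Davenport, On a principle of Lipschitz, {\it J. London Math. Soc.} 26 (1951).
\bibitem{Ein} L. Ein, Subvarieties of generic complete intersections, {\it Invent. Math.} 94 (1988).
\bibitem{Gr} A. Granville, Rational and integral points on quadratic twists of a given hyperelliptic curve, {\it Int. Math. Res. Not.} (2007).
\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, Movable curves and semistable sheaves, {\it Int. Math. Res. Not.} (2016).
\bibitem{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, {\it Ann. of Math.} 155 (2002).
\bibitem{McK} D. McKinnon, Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces, {\it Bull. London Math. Soc.} 43 (2011).
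\bibitem{OAI} OpenAI, Vojta's conjecture and strong Bombieri--Lang, preprint, 11 December 2026.
\bibitem{Pas} H. Pasten, Arithmetic derivatives through geometry of numbers, {\it Canad. Math. Bull.} 65 (2022).
\bibitem{Pey} E. Peyre, Libert\'e et accumulation, {\it Doc. Math.} 22 (2017).
\bibitem{Pi} J. Pila, Density of integral and rational points on varieties, {\it Ast\'erisque} 228 (1995).
\bibitem{PS} B. Poonen and M. Stoll, Most odd degree hyperelliptic curves have only one rational point, {\it Ann. of Math.} 180 (2014).
\bibitem{PV} B. Poonen and J. F. Voloch, Random Diophantine equations, in {\it Arithmetic of Higher-Dimensional Algebraic Varieties}, Progr. Math. 226, Birkh\"auser, 2004.
\bibitem{Se} J.-P. Serre, {\it Lectures on the Mordell--Weil Theorem}, Vieweg, 1989.
\bibitem{St} M. Stoll, On the average number of rational points on curves of genus 2, arXiv:0902.4165.
\bibitem{Voi} C. Voisin, On a conjecture of Clemens on rational curves on hypersurfaces, {\it J. Differential Geom.} 44 (1996).
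\bibitem{Voj} P. Vojta, A more general $abc$ conjecture, {\it Int. Math. Res. Not.} (1998), 1103--1116.
\end{thebibliography}

\end{document}
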